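\documentclass{amsart}
\usepackage{amssymb}
\title[The Vector-Valued Two-Phase Membrane Problem]{The Vector-Valued Two-Phase Membrane Problem -- a Critical Angle for the Regularity at Branch Points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{$2020$ {\it Mathematics Subject Classification.\/} Primary 35R35, Secondary 35J47.}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\def\R{{\bf R}}
\def\eps{\varepsilon}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\begin{abstract}
The system $\Delta u=\frac{u}{|u|}\chi_{\{u\ne0\}}$ is the vector-valued form of the two-phase membrane problem. At a branch point two phases meet, and their directions in the target enclose an angle $\theta$. We show in all dimensions that for $\theta>120^\circ$ the free boundary of every nearby solution lies on two $C^1$-graphs, and that its normal has the modulus of continuity $1/|\log r|$. The threshold is sharp: for every $\theta\le120^\circ$, arbitrarily small perturbations make the free boundary turn through a right angle. In three or more dimensions we construct, for every $\theta<120^\circ$, a branch point at which such turns accumulate.
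\end{abstract}
\maketitle

\section{Introduction}

The subject of this paper is the free boundary $\Gamma(u)=\Omega\cap\partial\{u\ne0\}$ of solutions $u:\Omega\to\R^m$ of
\begin{equation}\label{eq}
\Delta u=\frac{u}{|u|}\,\chi_{\{u\ne0\}}\qquad\text{in }\Omega\subset\R^n,\quad n\ge2 .
\end{equation}
These are the minimizers of $\int(|\nabla u|^2+2|u|)$. They describe a membrane with $m$ degrees of freedom which is pulled towards its rest position by a force of constant size. For $m=1$ the equation reads $\Delta u=\chi_{\{u>0\}}-\chi_{\{u<0\}}$, the two-phase membrane problem with equal weights.

In the scalar problem, growth and $C^{1,1}$-estimates go back to Weiss \cite{W} and Uraltseva \cite{U}, and global solutions were classified in \cite{SUW04}. The central question concerned the points where both phases meet with vanishing gradient. Shahgholian and Weiss \cite{SW} proved for $n=2$ that the free boundary cannot turn near such a point: it consists of two $C^1$-graphs in a common direction, uniformly for all nearby solutions. With Uraltseva they extended this to all $n$, and showed that the graphs need not be $C^{1,\rm Dini}$ \cite{SUW07}. Both proofs rest on the comparison principle and on the Alt--Caffarelli--Friedman formula.

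The system was introduced by Andersson, Shahgholian, Uraltseva and Weiss \cite{ASUW}, who pointed out that no counterpart of that formula seems to be available. They proved that $\Gamma(u)$ is a $C^{1,\alpha}$-surface near \emph{regular points}, where a blow-up limit is a half-space solution $\frac12(x\cdot e)_+^2\,a$. This part of the free boundary is in fact analytic (Fotouhi and Koch \cite{FK}); see \cite{DJS} for almost minimizers. The $C^{1,1}$-regularity of $u$ has recently been obtained by Du, Tang and Wang \cite{DTW}. These works do not describe the free boundary around \emph{branch points}, by which we mean points with a blow-up limit
\begin{equation}\label{cone}
p_{e,a,b}(x)=\tfrac12(x\cdot e)_+^2\,a+\tfrac12(x\cdot e)_-^2\,b,\qquad |e|=|a|=|b|=1,\quad a\ne b .
\end{equation}
For $m=1$ the angle $\theta$ between $a$ and $b$ is $\pi$. For $m\ge2$ every $\theta\in(0,\pi]$ occurs.

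We determine exactly for which angles the uniform two-graph theorem of \cite{SW} holds. \emph{If $\theta>2\pi/3$}, then for all $n$ and $m$ the free boundary of each solution close to $p_{e,a,b}$ lies on two $C^1$-graphs in the direction $e$, and its normal has the modulus of continuity $1/|\log r|$ (Theorem \ref{main}). By the example of \cite{SUW07}, the power of the logarithm cannot be raised in general. \emph{If $\theta\le2\pi/3$}, there are solutions arbitrarily close to $p_{e,a,b}$ whose free boundary has a normal perpendicular to $e$. For $n\ge3$ and every $\theta<2\pi/3$ there is even a single solution for which this happens in every neighborhood of a branch point of angle $\theta$ (Theorem \ref{sharp}). Whether such a single solution exists for $n=2$, or for $\theta=2\pi/3$, is not decided here.

The threshold is invisible in the linearized problem, in which the two phases do not interact. Each phase has its own approximate boundary plane, and to first order the small angle $Q$ between these planes is the same at all scales. Where the planes have crossed, the phases are joined in a thin layer by an orbit of $V''=V/|V|$. We prove that the energy $E=\frac12|V'|^2-|V|$ of this orbit drives $Q$ at second order. Roughly speaking,
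\[
r\,\frac{dQ}{dr}\approx c\,\beta(\theta)\,Q^2 ,
\]
where $\beta(\theta)$ has the sign of $E$. The orbit with $E=0$ sweeps out exactly $120^\circ$.

The closest antecedent of this mechanism is the work of Savin and Yu \cite{SY} on three ordered membranes. There, second-order corrections taken from one-dimensional profiles distinguish a stable from an unstable half-space solution and lead to a logarithmic modulus. Their proof uses a hidden comparison principle. We work instead with integral identities and with the conservation laws of the ODE along almost every normal line. The division of scales into a decaying, a neutral and a growing range follows ideas of Simon \cite{Si} and of Merle and Zaag \cite{MZ}.

\section{Notation and technical tools}

We write $x=(x',t)\in\R^{n-1}\times\R$, $t_\pm=\max(\pm t,0)$, $B_r'=B_r\cap\{t=0\}$ and $B_r^+=B_r\cap\{t>0\}$. The Laplacian in $x'$ is $\Delta'$. For $z\in\R^m$ let $\hat z=z/|z|$, with $\hat0=0$, so that \eqref{eq} reads $\Delta u=\hat u$. The norm and inner product of $L^2(B_1;\R^m)$ are $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$. We put
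\[
u_{y,r}(x)=r^{-2}u(y+rx),\qquad u_r=u_{0,r}.
\]
Let $M$ be the set of all functions \eqref{cone}, now allowing $a=b$. For $p=p_{e,a,b}\in M$ we call $e$ the direction of $p$ and denote the angle by $\theta(p)$. The half-space solutions are the functions $p_{e,a,0}$; at a regular point we call $e$ the normal. Whenever an element of $M$ appears in an estimate, its angle is assumed to be at least some $\theta_0>0$. Constants may depend on $n,m$ and $\theta_0$.

Solutions bounded in $L^2$ are locally bounded in $W^{2,q}$ for all $q<\infty$, and their limits are solutions. Kato's inequality gives $\Delta|u|\ge\chi_{\{u\ne0\}}$, and hence the usual non-degeneracy
\begin{equation}\label{nondeg}
\sup_{B_r(y)}|u|\ge\frac{r^2}{2n}\qquad\text{if }y\in\overline{\{u\ne0\}},\ B_r(y)\subset\Omega .
\end{equation}
The following result is needed only in Section \ref{sec:turn}.

\begin{theorem}[\cite{ASUW}]\label{weiss}
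For a solution $u$ in $B_1$, the function
\[
\Phi(u,r)=\int_{B_1}\big(|\nabla u_r|^2+2|u_r|\big)-2\int_{\partial B_1}|u_r|^2
\]
is non-decreasing on $(0,1)$, and it is constant only if $u$ is $2$-homogeneous. If $0\in\Gamma(u)$ and $\nabla u(0)=0$, then $u=O(|x|^2)$, and each blow-up limit $P$ at $0$ is a non-zero $2$-homogeneous solution with $\Phi(u,0+)=\Phi(P,1)=\int_{B_1}|P|$.
\end{theorem}

\begin{lemma}\label{diff}
Let $u,v$ be solutions in $B_1$, let $w=u-v$ and $R<1$. Then $|w|$ is subharmonic and
\begin{equation}\label{cacc}
\sup_{B_R}|w|^2+\int_{B_R}\Big(|\nabla w|^2+(|u|+|v|)(1-\hat u\cdot\hat v)\Big)\le C_R\|w\|^2 .
\end{equation}
If $\|w\|\le1$, then $\sup_{B_R}|\nabla w|\le C_R\|w\|^{1/2}$. For each unit vector $\tau$ the function $|\partial_\tau u|$ is subharmonic and
\begin{equation}\label{boch}
\tfrac12\Delta|\partial_\tau u|^2\ge|\nabla\partial_\tau u|^2 .
\end{equation}
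In particular,
\begin{equation}\label{tang}
\sup_{B_R}|\partial_\tau u|+\|\nabla\partial_\tau u\|_{L^2(B_R)}\le C_R\|w\|\qquad\text{if }\partial_\tau v=0 .
\end{equation}
\end{lemma}

\begin{proof}
We have $w\cdot\Delta w=(|u|+|v|)(1-\hat u\cdot\hat v)\ge0$. The inequalities of Kato and Caccioppoli give the subharmonicity and \eqref{cacc}. The gradient bound follows by interpolation from $|\Delta w|\le2$. The statements on $\partial_\tau u$ follow by taking for $v$ a translate of $u$ and passing to the limit in difference quotients. Together with \eqref{cacc} they yield \eqref{tang}.
\end{proof}

Let $\psi=\frac12(1-|x|^2)$. If $J$ is a homogeneous polynomial of degree $d$ vanishing on $\{t=0\}$, the divergence theorem for $\psi\,(J\cdot\nabla w-w\cdot\nabla J)$ gives
\begin{equation}\label{green}
\int_{B_1^+}(x\cdot\nabla w-d\,w)\cdot J=\int_{B_1^+}\psi\,(J\cdot\Delta w-w\cdot\Delta J)-\int_{B_1'}\psi\,w\cdot\partial_tJ .
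\end{equation}

Our first tool says that the difference of two solutions close to \eqref{cone} almost vanishes on the interface.

\begin{lemma}\label{trace}
Let $p=p_{e_n,a,b}$ belong to $M$ or be a half-space solution. Let $u,v$ be solutions in $B_1$ with $\|u-p\|,\|v-p\|\le\sigma$. Then for $R<1$ and every unit vector $\tau$,
\[
\|u-v\|_{L^2(B_R')}\le C_R\,\sigma^{1/10}\|u-v\|,\qquad
\|\partial_\tau u\|_{L^2(B_R')}\le C_R\,\sigma^{1/10}\|\partial_\tau u\| .
\]
\end{lemma}

\begin{proof}
The second estimate follows from the first, applied to translates of $u$ in a slightly smaller ball. Put $w=u-v$, $D=\|w\|$ and $h=\sigma^{2/5}$. By \eqref{cacc} we may assume that $\sigma$ is small. Let $B'=B'_{(1+R)/2}$, $S=B'\times(-2h,2h)$ and $S_\pm=S\cap\{\pm t>h\}$. If $\bar w(x')$ is the mean of $w(x',\cdot)$ over $(-2h,2h)$, then by \eqref{cacc}
\[
\|w(\cdot,t)-\bar w\|_{L^2(B')}^2\le ChD^2\qquad\text{for }|t|\le2h .
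\]
If $b=0$, then $w=0$ in $S_-$ by \eqref{nondeg}, and we are done. So let $p\in M$.

In $S$ we have $|\nabla u|+|\nabla v|\le Ch$. In $S_\pm$ both $|u|$ and $|v|$ are comparable to $h^2$, and $|\hat u-\hat p|\le C\sigma h^{-2}=Ch^{1/2}$. Moreover $h^2\int_{S_\pm}|\hat u-\hat v|^2\le CD^2$ by \eqref{cacc}. Let $z=|u|-|v|$. Since $w=z\hat u+|v|(\hat u-\hat v)$ and $|\nabla z|\le|\nabla w|+Ch|\hat u-\hat v|$, we get
\[
\int_{S_\pm}|w-z\hat p|^2\le Ch^2D^2,\qquad\int_{S_\pm}|\nabla z|^2\le CD^2 .
\]
Hence the means $z_\pm(x')$ of $z$ over $h<\pm t<2h$ satisfy
\begin{equation}\label{means}
\|\bar w-z_+a\|_{L^2(B')}^2+\|\bar w-z_-b\|_{L^2(B')}^2\le ChD^2 ,
\end{equation}
and $g=z_+-z_-$ satisfies $|g|\le CD$ and $\|\nabla g\|^2_{L^2(B')}\le CD^2/h$.

Every solution obeys $\partial_t|u|=\operatorname{div}(\partial_tu\cdot\nabla u)-\frac12\partial_t|\nabla u|^2$. We subtract these identities for $u$ and $v$ and test with $\Psi=\zeta^2g\,\min(h,(2h-|t|)_+)$, where $\zeta\in C_c^\infty(B')$ equals $1$ on $B_R'$. As $\|\nabla\Psi\|_{L^2}\le Ch^{1/2}D$,
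\[
h\int_{B'}\zeta^2g^2=\Big|\int_S z\,\partial_t\Psi\Big|\le Ch\int_S|\nabla w||\nabla\Psi|\le Ch^{3/2}D^2 .
\]
With \eqref{means} this gives $\|z_+(a-b)\|^2_{L^2(B_R')}\le Ch^{1/2}D^2$. The same bound follows for $\bar w$ and for $w(\cdot,0)$, and $h^{1/2}=\sigma^{1/5}$.
\end{proof}

The second tool replaces the Alt--Caffarelli--Friedman formula over ranges of scales on which the distance to $p$ is summable. It is a version of Carleman's formula for subharmonic functions in a half-space.

\begin{lemma}\label{mono}
Let $p$ belong to $M$ or be a half-space solution. Let $u$ be a solution in $B_1$ with $\int_{r_0}^1\|u_r-p\|^{1/10}\,\frac{dr}r\le A$, where $r_0\ge0$. Then for every unit vector $\tau$,
\[
\sup_{B_r}|\partial_\tau u|\le C(A)\,r\,\sup_{B_1}|\partial_\tau u|\qquad\text{for }r_0\le r\le1 .
\]
\end{lemma}

\begin{proof}
We may assume that $p$ has the direction $e_n$. Let $I(r)=\int_{B_1}|\partial_\tau u_r|\,|t|$. The local maximum principle with exponent $1/4$ and H\"older's inequality give $\sup_{B_{1/2}}|\partial_\tau u_r|\le CI(r)$. Apply \eqref{green} with $J=|t|$ in both half-balls to mollifications of the subharmonic function $|\partial_\tau u_r|$. With Lemma \ref{trace} we obtain, for $r\le1/4$,
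\[
-rI'(r)\le\int_{B_1'}|\partial_\tau u_r|\le C\|u_{2r}-p\|^{1/10}I(4r).
\]
Gronwall's inequality for $\max_{[r,1]}I$ completes the proof.
\end{proof}

\section{Classification of one-dimensional solutions}

Along solutions of $V''=\hat V$ the energy $E=\frac12|V'|^2-|V|$ and the angular momentum $L=V\wedge V'$ are constant.

\begin{lemma}\label{oned}
Let $V''=\hat V$ on $\R$. Suppose that $\hat V(+\infty)=a$ and $\hat V(-\infty)=b$ are unit vectors enclosing an angle $\theta>0$. Then the limits
\[
s^+=\lim_{t\to+\infty}(V'\cdot a-t),\qquad s^-=\lim_{t\to-\infty}(-V'\cdot b-|t|)
\]
exist, and with $s=\frac12(s^++s^-)$ the following holds.

1) If $s\le0$, then $V=\frac12(t+s^+)_+^2a+\frac12(t-s^-)_-^2b$ and $E=0$.

2) If $s>0$, then $V$ and $V'$ have no common zero, and $E=\beta(\theta)s^2$. Here $\beta(\theta)$ depends only on $\theta$ and has the sign of $\theta-2\pi/3$.

3) In both cases
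\begin{equation}\label{flux}
\int_0^\infty t\,(\hat V\cdot a-1)\,dt-V(0)\cdot a=E-\tfrac12(s^+)^2 ,
\end{equation}
and likewise on the negative half-line, with $|t|,b,s^-$ in place of $t,a,s^+$.
\end{lemma}

\begin{proof}
Let $L=0$. On each component of $\{V\ne0\}$, $\hat V$ is constant and $|V|''=1$, so no component is bounded. As $a\ne b$, the zero set is a non-empty compact interval. If $E=0$, then $V$ has the form in 1) and $s\le0$. Otherwise $E>0$ and $b=-a$, and after a translation $V=(\sqrt{2E}\,t+\frac12t|t|)a$. Thus $s=\sqrt{2E}$, which is 2) with $\beta(\pi)=\frac12$.

Let $L\ne0$. The orbit is planar, and $\rho=|V|>0$ solves $\rho''=1+|L|^2\rho^{-3}$. Since $|\hat V'|=|L|\rho^{-2}=O(t^{-4})$, we have $\hat V=a+O(t^{-3})$ and $V'=\rho'a+O(t^{-2})$ as $t\to+\infty$, and similarly at $-\infty$. So $s^\pm$ exist and $2s=\int_\R|L|^2\rho^{-3}>0$. The ratio $E/s^2$ is invariant under translation and scaling, so we may assume $\min\rho=\rho(0)=1$. Then $|L|^2=2+2E$ and $(\rho')^2=2E+2\rho-|L|^2\rho^{-2}$. With $z=1/\rho$, the total angle swept out by $\hat V$ is
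\[
\int_\R\frac{|L|}{\rho^2}\,dt=2\int_0^1\Big(1-z^2+\frac{z^{-1}-1}{1+E}\Big)^{-1/2}dz .
\]
This increases strictly from $0$ to $\pi$ as $E$ runs through $(-1,\infty)$. It therefore equals $\theta$, and $\theta$ determines $E$ and $s$. For $E=0$ its value is
\[
2\int_0^1\frac{\sqrt z\,dz}{\sqrt{1-z^3}}=\frac{2\pi}3 .
\]
This proves 1) and 2). The left side of \eqref{flux} is the limit as $t\to+\infty$ of
\[
tV'\cdot a-V\cdot a-\tfrac12t^2=\tfrac12(V'\cdot a)^2-V\cdot a-\tfrac12(V'\cdot a-t)^2 ,
\]
and 3) follows from the above asymptotics.
\end{proof}

The next lemma will be applied to the restrictions of a solution to normal lines.

\begin{lemma}\label{line}
There is $\kappa_0>0$ with the following property. Let $p(t)=\frac12t_+^2a+\frac12t_-^2b$ with angle at least $\theta_0$, and let $v''=\hat v+f$ on $(-1,1)$, where
\[
\|f\|_{L^2}+\sum_{t=\pm1}\big(|v-p|+|v'-p'|\big)(t)\le\kappa,\qquad0<\kappa\le\kappa_0 .
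\]
Then
\begin{align}
&\big||v|-\tfrac12t^2\big|\le C\kappa(\kappa+|t|)&&\text{for }|t|\le1,\label{l1}\\
&|v|\ge\tfrac14t^2,\quad|\hat v-\hat p|\le C\big(\kappa|t|^{-1/2}+\kappa^3|t|^{-3}\big)&&\text{for }C\kappa\le|t|\le1.\label{l2}
\end{align}
Consider moreover a sequence of such data and numbers $\eps_j\to0$ with $\kappa_j=O(\eps_j)$, $\|f_j\|_{L^2}=o(\eps_j)$, $a_j\to a$, $b_j\to b$ and
\[
\eps_j^{-1}\big(v_j'(1)\cdot a_j-1\big)\to s^+,\qquad\eps_j^{-1}\big(-v_j'(-1)\cdot b_j-1\big)\to s^- .
\]
Then a subsequence of $\eps_j^{-2}v_j(\eps_j\,\cdot)$ converges, in $C^1_{\rm loc}(\R)$ and weakly in $W^{2,2}_{\rm loc}(\R)$, to a solution $V$ as in Lemma \ref{oned} with these values of $a,b,s^+,s^-$.
\end{lemma}

\begin{proof}
Put $\lambda=\max(\kappa,|v(0)|^{1/2},|v'(0)|)$. As $\kappa\to0$ we have $v-p\to0$ in $C^1$, because $v$ is bounded in $W^{2,2}$ and the Cauchy problems at $t=\pm1$ are well posed as long as $p\ne0$. So $\lambda$ is small. We first prove the lemma with $\lambda$ in place of $\kappa$, and we consider only $t\ge0$.

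Clearly $|v'|\le t+2\lambda$ and $|v|\le C(t+\lambda)^2$. The energy and angular momentum of $v$ satisfy $E'=v'\cdot f$ and $L'=v\wedge f$. Hence
\[
|E|\le C\lambda t,\qquad|L|\le\lambda^3+C\lambda t^{5/2}\qquad\text{for }\lambda\le t\le1 .
\]
For $K\ge1$ let $[t_*,1]$ be the largest subinterval of $[K\lambda,1]$ ending at $1$ on which $|v|\ge t^2/4$. On this interval, integrating $|\hat v'|=|L||v|^{-2}$ from $1$ gives $|\hat v-a|\le C(\lambda t^{-1/2}+\lambda^3t^{-3})$. Since $v''\cdot a=1-\frac12|\hat v-a|^2+f\cdot a$, it follows that
\begin{equation}\label{shift}
\big|(v'(t)\cdot a-t)-(v'(1)\cdot a-1)\big|\le\|f\|_{L^2}+C\big(\lambda^2|\log\lambda|+\lambda^6t^{-5}\big).
\end{equation}
Thus $||v'|-t|\le C\lambda$, and $|v|=\frac12|v'|^2-E$ satisfies $||v|-\frac12t^2|\le C\lambda t$, with $C$ independent of $K$. For $K>4C$ this forces $t_*=K\lambda$. So \eqref{l1} and \eqref{l2} hold with $\lambda$.

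If $\lambda_j=O(\eps_j)$, the rescaled functions are locally bounded in $W^{2,2}$, and their forcing terms have $L^2$-norm $\eps_j^{-1/2}\|f_j\|_{L^2}\to0$. A limit $V$ solves $V''=\hat V$. By \eqref{l2} and \eqref{shift} it satisfies $|\hat V-a|\le Ct^{-3}$ and $|V'\cdot a-t-s^+|\le Ct^{-5}$ for large $t$. This is the convergence statement.

It remains to show that $\lambda\le C\kappa$ for small $\kappa$. Otherwise there is a sequence with $\kappa_j\to0$ and $\kappa_j/\lambda_j\to0$. With $\eps_j=\lambda_j$ we obtain a limit with $s^\pm=0$ and $\max(|V(0)|^{1/2},|V'(0)|)=1$. This contradicts Lemma \ref{oned} 1).
\end{proof}

\section{Expansion to second order at branch points}

Let $p=p_{e_n,a,b}\in M$ and $w^\perp=w-(w\cdot\hat p)\hat p$. A \emph{Jacobi field} of $p$ is a function $w\in W^{1,2}_{\rm loc}\cap L^\infty_{\rm loc}(B_1)$ such that
\[
\Delta w=2t^{-2}w^\perp\ \text{ in }\{t\ne0\},\qquad w=0\ \text{ on }\{t=0\}.
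\]
In $B_1^+$ the function $w\cdot a$ is harmonic and extends by odd reflection. The function $t^{-2}w^\perp$, regarded as a function of $(x',y)\in\R^{n-1}\times\R^5$ with $t=|y|$, is harmonic for $y\ne0$. It is $O(|y|^{-2})$, so the singularity is removable. The same holds for $t<0$. Expanding in harmonic polynomials, we obtain
\[
w=\sum_{d\ge1}w^{(d)},\qquad w_r=\sum_{d\ge1}r^{d-2}w^{(d)} .
\]
The $w^{(d)}$ are $d$-homogeneous Jacobi fields, mutually orthogonal in $L^2(B_1)$. On each side of $\{t=0\}$, $w^{(d)}\cdot\hat p$ is a harmonic polynomial odd in $t$, and $(w^{(d)})^\perp$ is $t^2$ times a polynomial in $x'$ and $t^2$. The fields of degree $1$ are spanned by $t_+a$ and $t_-b$. Those of degree $2$ form the orthogonal sum of
\begin{align*}
T_p&=\{(q\cdot x')\,t\,\hat p+t_+^2\xi+t_-^2\xi'\,:\,q\in\R^{n-1},\ \xi\perp a,\ \xi'\perp b\},\\
N_p&=\{(q\cdot x')\,|t|\,\hat p\,:\,q\in\R^{n-1}\}.
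\end{align*}
The fields in $N_p$ tilt the two phases against each other. For other directions of $p$ these objects are defined by rotation.

The set $M$ is a compact $C^2$-submanifold of $L^2(B_1)$ with tangent space $T_p$. The orthogonal projections $\Pi_{T_p}$ and $\Pi_{N_p}$ are Lipschitz functions of $p$. A function close to $M$ has a unique nearest point $\pi(\cdot)\in M$, and for small $z\in L^2(B_1)$
\begin{equation}\label{near}
\pi(p+z)=p+\Pi_{T_p}z+O(\|z\|^2).
\end{equation}

\begin{lemma}\label{lin}
Let $p^j\to p$ in $M$, all with direction $e_n$, and let $u^j$ be solutions in $B_1$ with $\|u^j-p^j\|\le\eps_j\to0$. Then a subsequence of $(u^j-p^j)/\eps_j$ converges to a Jacobi field of $p$, weakly in $L^2(B_1)$, strongly in $L^2_{\rm loc}(B_1)$, and in $C^1_{\rm loc}(B_1\setminus\{t=0\})$.
\end{lemma}

\begin{proof}
The bounds come from \eqref{cacc}. The equation and the $C^1$-convergence follow from the smoothness of $z\mapsto\hat z$ away from $0$. The boundary condition comes from Lemma \ref{trace}.
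\end{proof}

The same linearization gives a uniform version of the decay at regular points proved in \cite{ASUW}.

\begin{lemma}\label{onephase}
There is $\eps_1>0$ such that if $u$ is a solution in $B_1$, $0\in\Gamma(u)$ and $\|u-H_0\|\le\eps\le\eps_1$ for a half-space solution $H_0$, then $\|u_r-H\|\le C\eps^{1/2}r^{1/4}$ for some half-space solution $H$ and all $r\le1$.
\end{lemma}

\begin{proof}
Consider the solutions $G=\frac12(x\cdot e+l)_+^2a$ with $|l|\le1/4$. If $\|u-G\|\le\sigma$, then $u(0)=0$ and \eqref{nondeg} imply $|l|\le C\sigma^{1/2}$. We claim that for small $\sigma$ there is $G'$ of the same form with $\|u_{1/4}-G'\|\le\sigma/2$ and $|e'-e|+|a'-a|\le C\sigma$.

Take any sequence $u^j,G^j$ with $\sigma_j\to0$ and $e=e_n$. As in Lemma \ref{lin}, a subsequence of $(u^j-G^j)/\sigma_j$ converges to some $w$ with $\|w\|\le1$. By \eqref{nondeg}, $w=0$ for $t<0$, so $w$ has the above expansion. The sum $w^{(1)}+w^{(2)}$ is a variation of $G$ with respect to $(l,e,a)$. Changing these parameters by at most $C\sigma_j$, we find $\tilde G^j$ with
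\[
\lim_{j\to\infty}\sigma_j^{-1}\|(u^j-\tilde G^j)_{1/4}\|=\Big\|\sum_{d\ge3}4^{2-d}w^{(d)}\Big\|\le\frac14 .
\]
This proves the claim, and the lemma follows by iteration.
\end{proof}

We now compute the second-order term. For a $d$-homogeneous Jacobi field $J$ of $p\in M$ put
\[
\mathcal R(u,J)=\langle x\cdot\nabla(u-p)-d\,(u-p),J\rangle .
\]
Then
\begin{equation}\label{evol}
\frac d{dr}\Big(r^{2-d}\langle u_r-p,J\rangle\Big)=r^{1-d}\,\mathcal R(u_r,J).
\end{equation}

\begin{lemma}\label{second}
1) If $u$ is a solution in $B_2$ with $\|u-p\|_{L^2(B_2)}\le\sigma\le1$, then $|\mathcal R(u,J)|\le C_d\,\sigma^2\|J\|$.

2) Let $p^j\to p$ in $M$, all with direction $e_n$, and let $\eps_j\to0$. Let $u^j$ be solutions in $B_2$ such that $(u^j-p^j)/\eps_j$ is bounded in $L^2(B_2)$ and converges in $L^2_{\rm loc}(B_2)$ to $(q\cdot x')|t|\hat p$. If $J^j=(q_j\cdot x')|t|\hat p^j$ and $q_j\to q$, then
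\[
\eps_j^{-2}\,\mathcal R(u^j,J^j)\to2\beta(\theta(p))\int_{B_1'}\psi\,(q\cdot x')_+^3\,dx' .
\]
\end{lemma}

\begin{proof}
1) Let $p=p_{e_n,a,b}$ and $\|J\|=1$. In $B_1^+$ write $J=Ha+J^\perp$, where $|H|\le Ct$ and $|J^\perp|\le Ct^2$. By \eqref{green}, the contribution of $B_1^+$ to $\mathcal R(u,J)$ is
\begin{equation}\label{contrib}
\int_{B_1^+}\psi\Big(H\,(\hat u\cdot a-1)+(t^2-2|u|)\,(\hat u-a)\cdot\frac{J^\perp}{t^2}\Big)-\int_{B_1'}\psi\,\partial_tH\;u\cdot a .
\end{equation}
For a.e. $x'\in B_1'$ the function $v=u(x',\cdot)$ solves $v''=\hat v+f$ on $(-1,1)$ with $f=-\Delta'u(x',\cdot)$. Near $\{|x'|\le1,\ t=\pm1\}$ we have $|\Delta(u-p)|\le C|u-p|\le C\sigma$, and so $|\nabla(u-p)|\le C\sigma$. In Lemma \ref{line} we may therefore take
\[
\kappa(x')=\|\Delta'u(x',\cdot)\|_{L^2(-1,1)}+C\sigma ,
\]
and $\int_{B_1'}\kappa^2\le C\sigma^2$ by \eqref{tang}. If $\kappa(x')\le\kappa_0$, then \eqref{l1} and \eqref{l2} show that the line over $x'$ contributes at most $C\kappa^2$ to each term of \eqref{contrib}. Here we use $1-\hat v\cdot a=\frac12|\hat v-a|^2$ for $t\ge C\kappa$. If $\kappa(x')>\kappa_0$, the same is true because the integrands are bounded. The lower half-ball is treated alike.

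2) For $i<n$ the functions $W^j=\partial_iu^j/\eps_j$ converge weakly in $W^{1,2}_{\rm loc}(B_2)$ to $W=(q\cdot e_i)|t|\hat p$, and $\frac12\Delta|W|^2=|\nabla W|^2$. By \eqref{boch}, for every test function $\zeta\ge0$,
\[
\limsup_{j\to\infty}\int\zeta|\nabla W^j|^2\le\frac12\int|W|^2\Delta\zeta=\int\zeta|\nabla W|^2 .
\]
So the convergence is strong, and $\Delta'u^j/\eps_j\to0$ in $L^2_{\rm loc}(B_2)$. In particular the functions $\kappa_j^2/\eps_j^2$ are uniformly integrable on $B_1'$. Moreover, after passing to a subsequence,
\begin{equation}\label{ae}
\text{for a.e. }x'\in B_1',\text{ Lemma \ref{line} applies to }v_j=u^j(x',\cdot)\text{ with }s^\pm=q\cdot x' .
\end{equation}
Fix such an $x'$, put $s=q\cdot x'$, and consider
\[
\eps_j^{-2}\Big(\int_0^1\psi_+(x',t)\,t\,(\hat v_j\cdot a_j-1)\,dt-\psi(x',0)\,v_j(0)\cdot a_j\Big).
\]
Let $T$ be large. The interval $(1/T,1)$ contributes $o(1)$, because the limit of $(u^j-p^j)/\eps_j$ is parallel to $\hat p$, so that $\hat v_j-a_j=o(\eps_j)$ there. By \eqref{l2}, the interval $(T\eps_j,1/T)$ contributes at most $C/T$. On $(0,T\eps_j)$ we rescale; the rescalings $V_j$ of $v_j$ satisfy $\hat V_j=V_j''+o(1)\rightharpoonup\hat V$ in $L^2$. Letting $j\to\infty$ and then $T\to\infty$, we see from Lemma \ref{oned} that the expression converges to
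\[
\psi(x',0)\big(\beta(\theta(p))\,s_+^2-\tfrac12s^2\big).
\]
The negative half-line gives the same limit. We multiply by $q_j\cdot x'$ and integrate over $B_1'$, using the uniform integrability. The term $\psi s^3$ is odd in $x'$ and drops out. The result does not depend on the subsequence.
\end{proof}

For a solution $u$ in $B_1$ and $k\ge0$ we define, as long as $u_{2^{-k}}$ is close to $M$,
\[
\sigma_k=\dist(u_{2^{-k}},M),\qquad p_k=\pi(u_{2^{-k}}),\qquad Q_k=\|\Pi_{N_{p_k}}(u_{2^{-k}}-p_k)\|\le\sigma_k .
\]

\begin{proposition}\label{step}
Let $\Theta$ be a compact interval contained in $(2\pi/3,\pi]$ or in $(0,2\pi/3)$. There are $\eta\in(0,1/4)$ and positive $\sigma_*,c,C$ such that the following holds whenever $\sigma_0\le\sigma_*$ and $\theta(p_0)\in\Theta$.

1) $\sigma_1+\|p_1-p_0\|\le C\sigma_0$ and $\|p_2-p_1\|\le C\sigma_0^2$.

2) If $\Lambda\in\{1-\eta,1+\eta\}$ and $\sigma_1\ge\Lambda\sigma_0$, then $\sigma_2\ge\Lambda\sigma_1$.

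3) If $\sigma_1\ge(1-\eta)\sigma_0$ and $\sigma_2\le(1+\eta)\sigma_1$, then $Q_1\ge\sigma_1/2$ and
\[
Q_2\le Q_1-cQ_1^2\ \text{ if }\Theta\subset(2\pi/3,\pi],\qquad Q_2\ge Q_1+cQ_1^2\ \text{ if }\Theta\subset(0,2\pi/3).
\]
\end{proposition}

\begin{proof}
We may assume $\sigma_0>0$. The first estimate in 1) holds because $p_0$ is homogeneous. By \eqref{evol} and Lemma \ref{second} 1),
\begin{equation}\label{slow}
|\langle u_{1/4}-u_{1/2},J\rangle|\le C\sigma_0^2\|J\|\qquad\text{for }J\in T_{p_1}\oplus N_{p_1}.
\end{equation}
Since $u_{1/2}-p_1\perp T_{p_1}$, the second estimate follows from \eqref{near}.

For 2) and 3) consider a sequence of solutions with $\sigma_0\to0$; we omit its index. After rotations and along a subsequence, $p_0\to p$, and $(u-p_0)/\sigma_0$ converges to a Jacobi field $w\perp T_p$ with $\|w\|\le1$. Then $w_r\perp T_p$ for all $r$. Put
\[
F_k=\|w_{2^{-k}}\|^2=\sum_d4^{k(2-d)}\|w^{(d)}\|^2 .
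\]
By \eqref{near}, $(\sigma_k/\sigma_0)^2\to F_k$ for $k=1,2$, and $\|p_1-p_0\|=o(\sigma_0)$. If $F_1\ge\Lambda^2$ and $F_2\le\Lambda^2F_1$ for some $\Lambda>0$, then $w\ne0$ and, as $F_0\le1$,
\begin{equation}\label{three}
\sum_d\big(4^{2-d}-\Lambda^2\big)^2\|w^{(d)}\|^2=F_2-2\Lambda^2F_1+\Lambda^4F_0\le0 .
\end{equation}
This is impossible for $\Lambda=1\pm\eta$. Hence 2) holds for each fixed $\eta\in(0,1/4)$ once $\sigma_*$ is small.

Suppose that 3) fails for all choices of the constants. Then it fails along a sequence with $\eta,\sigma_0,c\to0$, and \eqref{three} holds with $\Lambda=1$. Thus $w=(q\cdot x')|t|\hat p$ and $\|w\|=1$. It follows that $(u-p_1)/\sigma_0\to w$ in $L^2_{\rm loc}(B_1)$, that $Q_1/\sigma_0$ and $\sigma_1/\sigma_0$ tend to $1$, and that $J=Q_1^{-1}\Pi_{N_{p_1}}(u_{1/2}-p_1)$ tends to $w$. By 1) and $N_{p_1}\perp T_{p_1}$, and then by \eqref{slow},
\[
Q_2=\|\Pi_{N_{p_1}}(u_{1/4}-p_1)\|+O(\sigma_0^3)=\langle u_{1/4}-p_1,J\rangle+O(\sigma_0^3).
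\]
We rotate so that $p_1$ has the direction $e_n$. Then \eqref{evol}, Lemma \ref{second} and bounded convergence give
\[
\frac{Q_1-Q_2}{\sigma_0^2}=\int_{1/4}^{1/2}\frac{\mathcal R(u_r,J)}{\sigma_0^2}\,\frac{dr}r+O(\sigma_0)\ \longrightarrow\ 2\log2\;\beta(\theta(p))\int_{B_1'}\psi\,(q\cdot x')_+^3 .
\]
The limit is non-zero and has the sign of $\theta(p)-2\pi/3$. So 3) holds far out in the sequence, a contradiction.
\end{proof}

We shall iterate Proposition \ref{step} as follows. Given $\bar\sigma\le\sigma_*$, let $k_3\le\infty$ be the first index with $\sigma_k>\bar\sigma$ or $\theta(p_k)\notin\Theta$. By 2) there are $0\le k_1\le k_2\le k_3$ such that
\begin{equation}\label{ranges}
\begin{aligned}
\sigma_{k+1}&\le(1-\eta)\sigma_k&&\text{for }k<k_1,\\
0<(1-\eta)\sigma_k\le\sigma_{k+1}&\le(1+\eta)\sigma_k&&\text{for }k_1\le k<k_2,\\
\sigma_{k+1}&\ge(1+\eta)\sigma_k>0&&\text{for }k_2\le k<k_3 .
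\end{aligned}
\end{equation}
For $k_1<k<k_2$, part 3) gives $Q_k\ge\sigma_k/2$ and compares $Q_{k+1}$ with $Q_k$.

\section{Uniform regularity of the free boundary above the critical angle}

We come to the main theorem. Let $Z=\{|x'|\le1/4,\ |t|\le1/4\}$.

\begin{theorem}\label{main}
Let $n\ge2$, $m\ge1$, and let $p^*=p_{e_n,a,b}$ have the angle $\theta>2\pi/3$. There are $\eps_0>0$ and $C$, depending only on $n,m,\theta$, with the following property. For every solution $u$ in $B_1$ with $\|u-p^*\|\le\eps_0$ there are a closed, possibly empty set $K\subset\{|x'|\le1/4\}$ and functions $g^\pm\in C^1(\R^{n-1})$, with $g^-\le g^+$ on $K$, such that
\begin{align*}
Z\cap\{u=0\}&=\{(x',t):x'\in K,\ g^-(x')\le t\le g^+(x')\},\\
Z\cap\Gamma(u)&=\{(x',g^+(x')):x'\in K\}\cup\{(x',g^-(x')):x'\in K\}.
\end{align*}
The $C^1$-norms of $g^\pm$ and the moduli of continuity of $\nabla g^\pm$ are bounded independently of $u$. The graphs are tangent wherever they meet over $K$, and
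\[
|\nabla g^\pm(x')-\nabla g^\pm(y')|\le\frac C{\big|\log|x'-y'|\big|}\qquad\text{for }x',y'\in K .
\]
In particular the free boundary has this structure near every point at which some blow-up limit is of the form \eqref{cone} with angle greater than $2\pi/3$.
\end{theorem}

For $m=1$ the set $K$ is the whole disc. For $m\ge2$ it need not be, since $u$ can pass from one phase to the other without vanishing.

The theorem rests on the next proposition, which shows that the solution does not turn at any scale around any free boundary point. We put $\phi=u\cdot(a-b)/|a-b|$ and write $\nabla_{\nu^\perp}$ for the part of the gradient orthogonal to $\nu$.

\begin{proposition}\label{noturn}
Let $p^*$ be as in Theorem \ref{main}. Let $u$ be a solution in $B_1$ with $0\in\Gamma(u)$ and $\|u-p^*\|\le\eps$, where $\eps$ is small, and put $\omega(r)=(\eps^{-1}+|\log r|)^{-1}$. There is a unit vector $\nu$ with $|\nu-e_n|\le C\eps$ such that
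\begin{align}
\sup_{B_r}|\nabla_{\nu^\perp}\phi|&\le C\omega(r)\,\big(r+|\nabla\phi(0)|\big)&&\text{for all }r\in(0,1/2],\label{T}\\
\pm\phi(\pm r\nu)&\ge c\,r\,\big(r+|\nabla\phi(0)|\big)&&\text{for all }r\in(0,1/2].\label{N}
\end{align}
Here either \eqref{N} holds for both signs, or it holds for one sign $\pm$ and $u$ vanishes near $0$ in the opposite cone $\{\mp x\cdot\nu>|x|/2\}$.
\end{proposition}

\begin{proof}
Let $\Theta\subset(2\pi/3,\pi]$ be a compact interval which is a relative neighborhood of $\theta$. We use \eqref{ranges}, choosing first $\bar\sigma$ and then $\eps$ small. The constants in Steps 1 and 2 do not depend on $\bar\sigma$.

\emph{Step 1: the decaying and the neutral range.} For $k\le k_1$ we have $\sigma_k\le(1-\eta)^k\eps$. For $k_1<k<k_2$, Proposition \ref{step} 3) gives $\sigma_k\le2Q_k$ and $1/Q_{k+1}\ge1/Q_k+c$. Together these yield $\sigma_k\le C(\eps^{-1}+k)^{-1}$ for all $k\le k_2$. Summing the estimates of Proposition \ref{step} 1), we obtain
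\begin{equation}\label{log}
\|u_{2^{-k}}-p_l\|\le C\omega(2^{-k})\qquad\text{for all finite }k\le l\le k_2 .
\end{equation}
If $k_2=\infty$, then $p_l$ converges to some $p_\infty$ with $\|u_r-p_\infty\|\le C\omega(r)$. Let $\nu$ be its direction. Then $\nabla u(0)=0$, and Lemma \ref{diff} gives \eqref{T}, as well as \eqref{N} for both signs.

\emph{Step 2: the growing range.} Let $k_2<\infty$. By \eqref{log} and \eqref{ranges} we have $k_2<k_3<\infty$. Put $R=2^{-k_2}$, $\rho=2^{-k_3}$, $\delta=\sigma_{k_2}$ and $\bar p=p_{k_2}$. Let $e$ be the direction of $\bar p$, oriented so that $|e-e_n|\le C\eps$. Since the $\sigma_k$ grow geometrically,
\begin{equation}\label{geom}
\|u_{2^{-k}}-\bar p\|\le C\sigma_k\le C\bar\sigma(1+\eta)^{k-k_3}\qquad\text{for }k_2\le k\le k_3 .
\end{equation}
For small $\bar\sigma$ this implies $\theta(p_{k_3})\in\Theta$, and hence $\sigma_{k_3}>\bar\sigma$. It also implies $1/\delta\ge c(k_3-k_2)$. Combined with $1/\delta\ge c(\eps^{-1}+k_2)$, this gives
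\begin{equation}\label{delta}
\delta\le C\omega(\rho).
\end{equation}
By \eqref{tang}, $|\nabla_{e^\perp}u|\le C\delta R$ in $B_{R/2}$. By \eqref{geom}, Lemma \ref{mono} applies to $u_{R/2}$ and shows that
\begin{equation}\label{keep}
\sup_{B_r}|\nabla_{e^\perp}u|\le C\delta r\qquad\text{for }\rho\le r\le R/2 .
\end{equation}
For $\rho\le r\le1/2$ we also have $|u_r-p^*|\le C\bar\sigma$ and $|\nabla u_r|\le C$ on $\overline{B_1}$. In view of \eqref{log}, \eqref{delta} and \eqref{keep}, both \eqref{T} and \eqref{N} hold in this range of $r$, for both signs and for any $\nu$ with $|\nu-e|\le C\delta$.

\emph{Step 3: the scales below $\rho$.} Let $U=u_\rho$. It is bounded in $L^2(B_2)$, its distance from $M$ exceeds $\bar\sigma$, and $|\nabla_{e^\perp}U|\le C\delta\le C\eps$ in $B_1$. By compactness and \eqref{nondeg}, if $\eps$ is small then $U$ is as close as we wish in $C^1(\overline{B_1})$ to a one-dimensional solution $V(t)$ with $0\in\Gamma(V)$, $\dist(V,M)\ge\bar\sigma$ and $|V-p^*|\le C\bar\sigma$. As $V(0)=0$, its angular momentum vanishes. So, up to exchanging the two sides,
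\[
\text{(A)}\quad V=\big(lt+\tfrac12t|t|\big)a'\qquad\text{or}\qquad\text{(B)}\quad V=\tfrac12t_+^2a'+\tfrac12(t+l)_-^2b' ,
\]
with $a'$ close to $a$ and $l\ge\gamma:=c\bar\sigma$. From now on constants may depend on $\gamma$. By \eqref{delta},
\begin{equation}\label{min}
\min\big(\delta,(r/\rho)^{1/4}\big)\le C\omega(r)\qquad\text{for }r\le\rho .
\end{equation}

In case (A) we have $c\rho\le\partial_e\phi\le C\rho$ in $B_\rho$. Put $\nu=\nabla\phi(0)/|\nabla\phi(0)|$. Then $|\nu-e|\le C\delta$ by \eqref{keep}, and \eqref{N} holds for $r\le\rho$ and both signs. By \eqref{keep} and the $C^{1,1/4}$-bound for $U$, we have $|\nabla_{\nu^\perp}\phi|\le C\rho\min(\delta,(r/\rho)^{1/4})$ in $B_r$. With \eqref{min} this is \eqref{T}.

In case (B), Lemma \ref{onephase} applies to $U_\gamma$. It gives a half-space solution $H=p_{\nu,a'',0}$ close to $\frac12t_+^2a'$ such that
\[
\|u_r-H\|\le\eps'(r/\rho)^{1/4}\qquad\text{for }r\le\gamma\rho,
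\]
where $\eps'\to0$ as $\eps\to0$. Lemma \ref{mono} with $p=H$ now extends \eqref{keep} to all $r\le\rho$. Letting $r\to0$ there, we find $|\nu-e|\le C\delta$. Together with \eqref{tang} this gives $|\nabla_{\nu^\perp}u|\le Cr\min(\delta,(r/\rho)^{1/4})$ in $B_r$, and \eqref{T} follows. Since $\nabla u(0)=0$, estimate \eqref{N} with the sign $+$ follows from the closeness to $H$ for $r\le\gamma\rho/2$, and from the closeness to $V$ for $\gamma\rho/2\le r\le\rho$. By \eqref{nondeg}, $u$ vanishes near $0$ in $\{-x\cdot\nu>|x|/2\}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By \eqref{cacc}, the zeros of $u$ in $Z$ lie in $\{|t|\le C\eps_0^{1/2}\}$. For $y\in\Gamma:=Z\cap\Gamma(u)$, Proposition \ref{noturn} applies to $u_{y,1/2}$ with $\eps=C\eps_0^{1/2}$. It gives a vector $\nu(y)$ for which \eqref{T} and \eqref{N} hold with center $y$ and $r\le1/4$. Let $\Gamma^\pm$ be the set of $y\in\Gamma$ at which \eqref{N} holds with the sign $\pm$, so that $\Gamma=\Gamma^+\cup\Gamma^-$. We claim that, with $r=|y-z|$,
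\begin{align}
|\nu(y)-\nu(z)|&\le C\omega(r)&&\text{for }y,z\in\Gamma,\label{w1}\\
\pm(z-y)\cdot\nu(y)&\le C\omega(r)^{1/2}\,r&&\text{for }y\in\Gamma^\pm,\ z\in Z\cap\{u=0\}.\label{w2}
\end{align}
Both are clear for $r>1/8$. Let $r\le1/8$ and $A=r+|\nabla\phi(y)|$.

For \eqref{w1} we may assume $|\nabla\phi(z)|\le|\nabla\phi(y)|$. By \eqref{N} there is $x\in B_r(y)\subset B_{2r}(z)$ with $|\nabla\phi(x)|\ge cA$. By \eqref{T}, this gradient lies within $C\omega(r)A$ of both lines $\R\nu(y)$ and $\R\nu(z)$, and \eqref{w1} follows.

For \eqref{w2} let $y\in\Gamma^+$ and $h=(z-y)\cdot\nu(y)>0$. The segment from $z$ to $y+h\nu(y)$ is orthogonal to $\nu(y)$. By \eqref{N} and \eqref{T},
\[
c\,(h/r)^2\,rA\le\phi(y+h\nu(y))-\phi(z)\le C\omega(r)\,rA ,
\]
which is \eqref{w2}. The case $y\in\Gamma^-$ is symmetric.

By \eqref{w1} the sets $\Gamma^\pm$ are closed. Let $K$ be the projection of $Z\cap\{u=0\}$ onto $\{t=0\}$. For $x'\in K$ let $y$ and $z$ be the highest and the lowest zero over $x'$ in $Z$; both belong to $\Gamma$. By \eqref{w2} there is no zero above a point of $\Gamma^+$ and none below a point of $\Gamma^-$. So $y$ and $z$ are the only points of $\Gamma$ over $x'$. The last sentence of Proposition \ref{noturn} shows that $y\in\Gamma^+$ and $z\in\Gamma^-$. If $y\ne z$, then $y\notin\Gamma^-$, so $u$ vanishes just below $y$, and hence on the whole segment from $z$ to $y$.

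Thus $\Gamma^\pm$ are the graphs of functions $g^\pm$ on $K$, and the zero set is as stated. By \eqref{w1} and \eqref{w2}, the functions $g^\pm$ with the prescribed gradients $-\nu'/\nu_n$ satisfy the hypotheses of Whitney's extension theorem with the modulus $C\omega^{1/2}$ (see \cite[Chapter VI]{St}). This gives the $C^1$-extensions and the uniform bounds. The remaining assertions follow from \eqref{w1}.
\end{proof}

\section{Turning of the free boundary below the critical angle}\label{sec:turn}

We call a regular point \emph{vertical} if its normal $\nu$ is perpendicular to $e_n$. At such a point the rescaled free boundaries converge, by Lemma \ref{onephase} and \eqref{nondeg}, to the plane $\nu^\perp$, which contains $e_n$. So in no neighborhood of a vertical point is the free boundary contained in finitely many Lipschitz graphs in the direction $e_n$.

\begin{theorem}\label{sharp}
Let $m\ge2$, and let $p=p_{e_n,a,b}\in M$ have the angle $\theta>0$.

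1) If $n\ge2$ and $\theta\le2\pi/3$, there are solutions $u^j$ converging to $p$ uniformly in $B_1$ with vertical points $y^j\to0$.

2) If $n\ge3$ and $\theta<2\pi/3$, there is a solution $u$ in $B_1$ such that $u_r\to p$ as $r\to0$ and such that the vertical points of $u$ accumulate at $0$.
\end{theorem}

It suffices to treat $m=2$, which we assume from now on. The source of vertical points is the following proposition.

\begin{proposition}\label{turn}
Let $p^j\to p$ in $M$, all with direction $e_n$, where $0<\theta(p)<2\pi/3$. Let $u^j$ be solutions in $B_2$ and $\eps_j\to0$, and suppose that $(u^j-p^j)/\eps_j\to J=(q\cdot x')|t|\hat p$ in $L^2(B_2)$ with $q\ne0$. Then, along a subsequence, $u^j$ has a vertical point $y^j$, and $y^j\to0$.
\end{proposition}

\begin{proof}
Let $\Phi_*=\frac12\int_{B_1}t^2$, the value of $\Phi$ on $M$.

\emph{Step 1: a non-zero $2$-homogeneous solution $P:\R^n\to\R^2$ with $\int_{B_1}|P|<\Phi_*$ is a half-space solution.} The set $\{P=0\}$ has positive measure, for otherwise $\Delta|P|\ge1$, which by homogeneity gives $\int_{B_1}|P|\ge\Phi_*$. If $n\ge3$, there is a unit vector $\tau$ with $\int_{\partial B_1}\partial_\tau P=0$, because $m=2$. For the $1$-homogeneous function $W=\partial_\tau P$, inequality \eqref{boch} yields
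\[
\int_{\partial B_1}|\nabla_{\partial B_1}W|^2\le(n-1)\int_{\partial B_1}|W|^2 .
\]
So $W$ is an extremal of Poincar\'e's inequality, and hence linear. It vanishes a.e. on $\{P=0\}$, and therefore everywhere. By induction we may assume $n=2$.

In polar coordinates $P=r^2Y(\varphi)$, where $Y''+4Y=\hat Y$. The conserved quantities $Y\wedge Y'$ and $\frac12|Y'|^2+2|Y|^2-|Y|$ are zero. So on each component of $\{Y\ne0\}$, $\hat Y$ is constant and $|Y|=\frac12\sin^2(\varphi-\varphi_0)$. Each component has length $\pi$, and there is room for only one.

\emph{Step 2: choice of $y^j$.} Let $D_j$ be the set of points with $|x'|\le1$ and $|t|\le1$ at which $u^j$ and $\nabla u^j$ vanish. Let $D_j'$ be its projection onto $\{t=0\}$.

Each ball $B'\subset B_1'\cap\{q\cdot x'<0\}$ meets $D_j'$ for large $j$. Otherwise, along a subsequence, $u^j\ne0$ a.e. in $B'\times(-1,1)$, so that $(|u^j|-|p^j|)/\eps_j$ is subharmonic there. But its limit $(q\cdot x')|t|$ is not. On the other hand, pass to a subsequence for which \eqref{ae} holds. By Lemma \ref{line} and Lemma \ref{oned} 2), almost every $x'$ with $q\cdot x'>0$ lies outside $D_j'$ for large $j$.

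Hence there are $x_j'\notin D_j'$ with $x_j'\to0$ and $d_j=\dist(x_j',D_j')\to0$. The open cylinder $\{|x'-x_j'|<d_j\}$ is disjoint from $D_j$ and has a point $y^j\in D_j$ on its boundary. Clearly $y^j\in\Gamma(u^j)$ and $y^j\to0$. If $y^j$ is regular with normal $\nu$, then by \eqref{nondeg} the rescalings of $D_j$ around $y^j$ eventually contain every compact subset of $\{x\cdot\nu<0\}$. So $\nu$ is the inner normal of the cylinder, and $y^j$ is vertical.

\emph{Step 3: $y^j$ is regular for large $j$.} Suppose not, and let $v^j=u^j(y^j+\cdot)$. Along a subsequence, Step 1 and Theorem \ref{weiss} give
\begin{equation}\label{pinch}
\Phi_*\le\Phi(v^j,r)\le\Phi(v^j,1)=\Phi_*+o(1)\qquad\text{for all }r\le1 .
\end{equation}
With $h_j=y^j\cdot e_n$ we have, in $L^2(B_1)$,
\[
v^j-p^j=h_j\,t\,\hat p+\eps_jJ+o(|h_j|+\eps_j).
\]
The fields $t\hat p$ and $J$ have degrees $1$ and $2$ and are orthogonal to $T_p$. By \eqref{near}, the numbers $\sigma_k$ of $v^j$ satisfy $\sigma_1\ge(1-\eta)\sigma_0>0$ for large $j$. Here $\eta$ belongs to a compact interval $\Theta\subset(0,2\pi/3)$ with $\theta(p)$ in its interior. So, for a small fixed $\bar\sigma$, \eqref{ranges} holds with $k_1=0$.

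For $0<k<k_2$, Proposition \ref{step} 3) gives $Q_{k+1}-Q_k\ge cQ_k^2\ge c\sigma_k^2/4>0$. Hence $k_2<\infty$ and $\sum_{k<k_2}\sigma_k^2\le C\bar\sigma$. By the geometric growth beyond $k_2$, also $k_3<\infty$ and $\sum_{k<k_3}\sigma_k^2\le C\bar\sigma$. By Proposition \ref{step} 1), $\|p_{k_3}-p\|\le C\bar\sigma$. Thus $\theta(p_{k_3})\in\Theta$, and so $\bar\sigma<\sigma_{k_3}\le C\bar\sigma\le\sigma_*$.

A subsequence of $(v^j)_{2^{-k_3}}$ converges in $C^1(\overline{B_1})$ to a solution $U$ with $\bar\sigma\le\dist(U,M)\le\sigma_*$ and $\theta(\pi(U))\in\Theta$. By \eqref{pinch}, $U$ is homogeneous. Its numbers $\sigma_k>0$ and $Q_k$ are therefore independent of $k$, which contradicts Proposition \ref{step} 3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
\emph{Step 1: proof of 1).} Let $B$ be a ball centered at $0$, let $s(x')$ be a harmonic polynomial, and put $J=s(x')|t|\hat p$. Let $u$ be the solution in $B$ with boundary values $p+\eps J$; it exists and is unique by strict convexity of the energy. Since $|u-p|$ is subharmonic, $|u-p|\le C\eps$. The distribution $\Delta J$ is the measure on $\{t=0\}$ with density $s\,(a+b)$. Testing the equation of $z=u-p-\eps J$ with $z$ gives
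\[
\int_B|\nabla z|^2=-\int_B(1-\hat u\cdot\hat p)\big(|u|+\tfrac12t^2+\eps s|t|\big)+\eps\int_{B\cap\{t=0\}}s\,(a+b)\cdot(u-p).
\]
The first term on the right is at most $C\eps^3$. The second is $o(\eps^2)$ by Lemma \ref{trace} and the bound $|u-p|\le C\eps$. Hence
\begin{equation}\label{data}
(u-p)/\eps\to J\quad\text{in }L^2(B)\text{ as }\eps\to0 ,
\end{equation}
uniformly for bounded $s$ and $\theta\ge\theta_0$. With $B=B_2$ and $s=x_1$, Proposition \ref{turn} proves 1) for $\theta<2\pi/3$. A diagonal sequence gives the case $\theta=2\pi/3$.

\emph{Step 2: construction of a branch point.} For 2) we may assume $n=3$, since solutions can be extended constantly in further variables. Let $S$ be the reflection of $\R^2$ exchanging $a$ and $b$. Let $I\subset(0,2\pi/3)$ be a compact interval with $\theta$ in its interior. For $\vartheta\in I$ let $p^\vartheta=p_{e_3,a_\vartheta,Sa_\vartheta}$ have the angle $\vartheta$, with $a_\vartheta$ continuous in $\vartheta$ and $p^\theta=p$. For $(\vartheta,l)\in I\times[-1,1]$ and small $\eps$, let $u$ be the solution in $B_1$ with boundary values
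\[
p^\vartheta+\eps\,(l+x_1^2-x_2^2)\,|t|\,\hat p^\vartheta .
\]
It depends continuously on $(\vartheta,l)$. By uniqueness it is even in $x_1$ and in $x_2$, and $u(x',-t)=Su(x',t)$. The $p_k$ inherit these symmetries, so they have the direction $e_3$. A symmetric Jacobi field of $p_k$ of degree $1$ is a multiple of $|t|\hat p_k$. One of degree $2$ lies in $T_{p_k}$. One of degree $3$ has the form
\begin{equation}\label{cubic}
\big(\mu_1x_1^2+\mu_2x_2^2-\tfrac13(\mu_1+\mu_2)t^2\big)\,|t|\,\hat p_k .
\end{equation}
Let $G_k=\langle u_{2^{-k}}-p_k,|t|\hat p_k\rangle/\|t\|$. By Lemma \ref{lin} and \eqref{near}, whenever $\sigma_k$ is small enough and $\theta(p_k)\ge\theta_0$,
\[
|G_{k+1}-2G_k|\le10^{-3}\sigma_k,\qquad\sigma_{k+1}\le2|G_k|+\big(\tfrac12+10^{-3}\big)\sigma_k .
\]
Consequently $|G_k|\le\sigma_k/40$ implies $\sigma_{k+1}\le0.6\,\sigma_k$, whereas $\pm G_k>\sigma_k/40$ implies $\pm G_{k+1}>\sigma_{k+1}/40$.

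Let $A_\pm$ be the set of parameters for which there is a first $k$ with $|G_k|>\sigma_k/40$, and $\pm G_k>0$ for this $k$. Up to that index $\sigma_k+\|p_k-p^\vartheta\|\le C\eps$, so the two implications are available, also for nearby parameters. They show that the disjoint sets $A_\pm$ are open. By \eqref{data}, $A_\pm\supset I\times\{\pm1\}$. The complement of $A_+\cup A_-$ is thus a compact set separating the top of the rectangle from its bottom. It contains a connected set joining the other two sides.

On this connected set, $p_k$ converges uniformly to some $p_\infty$, with $\|p_\infty-p^\vartheta\|\le C\eps$. So $\theta(p_\infty)$ is continuous there and takes values on both sides of $\theta$. We fix parameters with $\theta(p_\infty)=\theta$; by symmetry $p_\infty=p$. The numbers $\delta_k=\|u_{2^{-k}}-p\|$ are comparable to $\sigma_k$, and
\begin{equation}\label{decay}
\delta_0\le C\eps,\qquad\delta_{k+i}\le C\,(0.6)^i\,\delta_k\quad\text{for all }k,i\ge0 .
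\end{equation}
In particular $u_r\to p$.

\emph{Step 3: the cubic term persists.} Let $\Pi$ be the orthogonal projection onto the Jacobi fields of $p$ of degree $3$, and put $X_k=2^k\,\Pi(u_{2^{-k}}-p)$. By \eqref{evol}, Lemma \ref{second} 1) and \eqref{decay},
\[
\|X_{k+1}-X_k\|\le C2^k\delta_{k-1}^2\le C\eps^2(0.72)^k\qquad\text{for }k\ge1 .
\]
Moreover $X_1=\eps(x_1^2-x_2^2)|t|\hat p+o(\eps)$, by \eqref{data} and because $p^\vartheta-p$ lies within $C\eps^2$ of $T_p$. We now fix $\eps$ small. Then $X_k$ converges to a field $X$ of the form \eqref{cubic}, with $p$ in place of $p_k$ and with $\mu_1>0>\mu_2$.

It follows that $\delta_k\ge c\,2^{-k}$, and so $\limsup\delta_{k+1}/\delta_k\ge1/2$. By Lemma \ref{lin}, a subsequence of $(u_{2^{-k}}-p)/\delta_k$ converges to a Jacobi field $w$ with $\|w\|\le1$ and $\|w_{1/2}\|\ge1/2$. By \eqref{decay}, $w$ has no terms of degree $1$ or $2$. Hence $w$ is homogeneous of degree $3$, and it is a positive multiple of $X$.

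Choose $x_*\in B_{1/2}'\setminus\{0\}$ on the cone $\mu_1x_1^2+\mu_2x_2^2=0$. As $\rho\to0$, $w_{x_*,\rho}$ converges to $(q\cdot x')|t|\hat p$ with $q\ne0$, while $p_{x_*,\rho}=p$. So a diagonal sequence of the solutions $(u_{2^{-k}})_{x_*,\rho}$ satisfies the hypotheses of Proposition \ref{turn}. Their vertical points correspond to vertical points of $u$ converging to $0$.
\end{proof}

\end{document}
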